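# Sign-changing solutions of the critical fractional Dirichlet problem in convex domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the Laplacian, the Dirichlet problem with the critical Sobolev power has no nontrivial solution in a smooth bounded star-shaped domain. Ros-Oton and Serra proved the fractional analogue for positive solutions and left the sign-changing case open. We show that the analogue is false. For every $s\in(0,1)$ and every sufficiently large dimension divisible by four, there are uniformly convex domains, arbitrarily $C^2$-close to a ball, in which the critical problem has a sign-changing solution.

## 1. Introduction

For subcritical reactions, the variational theory of the fractional ($p$-)Laplacian produces positive, negative and nodal solutions on arbitrary smooth bounded domains; see Iannizzotto and Livrea [IL]. We study, for $p=2$, the endpoint at which existence was expected to stop:
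$$(-\Delta)^su=|u|^{\frac{4s}{N-2s}}u\ \text{ in }\Omega,\qquad u=0\ \text{ in }\mathbb R^N\setminus\Omega. \tag{1.1}$$

Let $\Omega$ be bounded, smooth and star-shaped, and let $d_\Omega$ be the distance to its complement. For $s=1$, Pohozaev's identity and unique continuation force $u\equiv0$. For $0<s<1$, the best previous results are as follows.

* Fall and Weth [FW] and Ros-Oton and Serra [RS1] excluded positive solutions.
* Ros-Oton and Serra [RS1] excluded all nontrivial bounded solutions for *supercritical* powers in $C^{1,1}$ star-shaped domains. They stated that nonexistence of sign-changing solutions at the critical power "remains open".
* In strictly star-shaped domains, their identity shows that a solution of (1.1) has $u/d_\Omega^s=0$ on $\partial\Omega$. The missing step has been regarded as a boundary unique continuation theorem [MSS]. Related Hopf lemmas for sign-changing solutions are in [DSV].
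* Solutions exist in some contractible domains that are not star-shaped [MSS].

A Pohozaev identity for general $p$ was proposed in [ILPS] and recently proved, for $s>\frac12-\frac1p$, by Ortega [O]. It leaves the same gap at the critical power.

We answer the question in the negative.

**Theorem 1.** *There is $N_0$ such that the following holds for every $N\ge N_0$ divisible by $4$ and every $s\in(0,1)$. There are $\gamma>0$ and a sequence of bounded, uniformly convex $C^{2,\gamma}$ domains $\Omega\subset\mathbb R^N$, converging to the unit ball in $C^2$, in each of which (1.1) has a sign-changing solution $u\in C^1(\mathbb R^N)$.*

*This solution is positive in $\Omega$ near $\partial\Omega$, and $u/d_\Omega^s=0$ on all of $\partial\Omega$.*

Thus both the nonexistence statement and the boundary unique continuation property fail, even for $s$ arbitrarily close to $1$. We do not compute $N_0$. We do not decide the case of the exact ball, the remaining dimensions, or $p\ne2$.

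**Idea of the proof.** Unlike a harmonic function, an $s$-harmonic function can have a strict local minimum. We place many bubbles of both signs on three concentric layers of tori, so that their potential has a slightly negative minimum at the origin. Near the origin we solve an obstacle problem instead of the equation. The solution then vanishes to first order on a small, nearly round set. An inversion turns the complement of that set into $\Omega$.

Bubbles distributed along tori go back to del Pino, Musso, Pacard and Pistoia [DMPP]. Weighted norms for many bubbles follow Wei and Yan [WY]. Section 7 follows the free boundary strategy of [CSS] and the De Silva–Savin method as used in [AR].

## 2. Notation and quoted results

Put
$$a=N-2s,\quad \alpha=\frac a2,\quad \eta=\frac{4s}a,\quad m=2+\eta=\frac N\alpha,\quad f(t)=|t|^\eta t,\quad U=(1+|x|^2)^{-\alpha}.$$
Multiply Lebesgue measure by a constant so that $\int f(U)=1$, and let $Ig(x)=\int|x-y|^{-a}g(y)\,dy$. Then $L=I^{-1}$ is a positive multiple of $(-\Delta)^s$. The bubbles $U_{\mu,\xi}=\mu^{-\alpha}U((x-\xi)/\mu)$ satisfy
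$$U_{\mu,\xi}=If(U_{\mu,\xi}),\qquad \int f(U_{\mu,\xi})=\mu^\alpha .$$

We use standard interior estimates for $L$ and the following facts.

**(F1)** [DDS] Every bounded solution of $L\psi=f'(U)\psi$ is a linear combination of $Z^0=\partial_\mu U_{\mu,0}|_{\mu=1}$ and $Z^i=-\partial_iU$, $1\le i\le N$.

**(F2)** [S] For $\varphi\in C_c(\mathbb R^N)$ there is a least nonnegative $L$-superharmonic function $\mathcal R\varphi\ge\varphi$. It inherits the modulus of continuity of $\varphi$, and it is $C^1$ if $\varphi\in C^{1,\beta}$ for some $\beta>0$. Moreover $\mathcal R\varphi=I\varrho$ for a measure $\varrho\ge0$ supported in $\{\mathcal R\varphi=\varphi\}$.

By minimality, $\mathcal R$ is monotone and subadditive. Since $U$ is $L$-superharmonic,
$$|\mathcal R\varphi-\mathcal R\varphi'|\le\mathcal R|\varphi-\varphi'|,\qquad \mathcal R\varphi\le C\|\varphi^+\|_\infty U(x/r)\ \text{ if }\operatorname{supp}\varphi^+\subset B_r. \tag{2.1}$$

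**(F3)** [BIK] A positive multiple $\varrho_0$ of $(1-|x|^2)_+^{1-s}$ satisfies $I\varrho_0=1-\frac aN|x|^2$ in $B_1$.

The boundary estimates we need are stated in Section 7. In Sections 3 and 4, all asymptotics as $N\to\infty$ are uniform in $s$.

## 3. A balanced planar lattice

Consider three translates of the lattice $\mathbb Z\times h\mathbb Z\subset\mathbb R^2\subset\mathbb R^N$, through
$$b_1=(0,0),\qquad b_2=(1/2,0),\qquad b_3=(0,h/2).$$
Give the points of class $k$ a charge $q_k$ and a height $z_k$ in a third direction, with $z_3=0$. Their interaction matrix is
$$M_{kl}(z,h)=\sum_{x\in\mathbb Z\times h\mathbb Z}\big(|b_k-b_l+x|^2+(z_k-z_l)^2\big)^{-\alpha},$$
where $x=0$ is omitted if $k=l$.

Suppose $M(0,h)q=0$. Enumerate all the points as $x_i$, with $x_k=b_k$ for $k\le3$, and set
$$\phi_i=q_i|x-x_i|^{-a},\qquad\phi=\sum_i\phi_i.$$
The function $\phi-\phi_i$ vanishes at $x_i$ and is even about $x_i$, so it is $O(|x-x_i|^2)$. Therefore the integrals
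$$D_k=\int\Big(f(\phi)-\sum_if(\phi_i)\Big)\phi_k,\qquad k=1,2,3,$$
converge absolutely. Put $\mathcal C=D_1+D_2+D_3$.

**Lemma 2.** *For large $N$ there are $h_*>1$ and $q^*=(q_1^*,q_2^*,1)$, with $q_1^*,q_2^*<0<\sum_kq_k^*$, such that at $(z,h)=(0,h_*)$:*

1. *$Mq^*=0$ and $S':=q^*\cdot\partial_hM\,q^*\neq0$.*
2. *The $2\times2$ matrices $M'=(M_{kl})_{k,l\le2}$ and $M''=D_z^2(\frac12q^*\cdot Mq^*)$ are invertible.*
3. *$\mathcal C\ne0$.*

*Proof.* Let $h_0>1$ solve $h_0^2(1+h_0^2)=4$. For $z=0$ and $h$ near $h_0$,
$$M_{kk}\sim2,\qquad M_{12}\sim2\cdot4^\alpha,\qquad M_{13}\sim2(4/h^2)^\alpha,\qquad M_{23}\sim4\big(4/(1+h^2)\big)^\alpha .$$
The relative errors and their $h$-derivatives are exponentially small. In particular $M'$ is invertible. With $q_3=1$, the equations $(Mq)_1=(Mq)_2=0$ give
$$q_1\sim-2(1+h^2)^{-\alpha},\qquad q_2\sim-h^{-2\alpha}.$$

Put $\Theta=(4/(h^2(1+h^2)))^\alpha$. For $h-h_0=O(1/\alpha)$, the function $S(h)=q\cdot Mq=(Mq)_3$ equals $2-8\Theta+o(1)$ in $C^1$. It therefore has a simple zero $h_*$, at which $\Theta\to1/4$. Its derivative there is $S'$. This proves (1).

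Call an unordered pair of points a bond, and give it the weight $w_{ij}=q_iq_j|x_i-x_j|^{-a}$. Modulo lattice translations, the principal bonds are these:

| classes | number | length$^2$ | limit of $w$ |
|---|---|---|---|
| 3, 3 | 1 | $1$ | $1$ |
| 1, 2 | 2 | $1/4$ | $1/2$ |
| 1, 3 | 2 | $h^2/4$ | $-1/2$ |
| 2, 3 | 4 | $(1+h^2)/4$ | $-1/4$ |

For all other bonds, $|w_{ij}|^{1/\alpha}$ is at most a constant smaller than $1$, and is $O(|x_i-x_j|^{-2})$. So the sum of $|w|^{1/3}$ over them tends to zero. Summing over all bonds modulo translations,
$$\sum w=\tfrac12q^*\cdot Mq^*=0,\qquad\sum w\log|w|\to\log4. \tag{3.1}$$

The quadratic part in $z$ of $\frac12q^*\cdot Mq^*$ is $-\alpha\sum_{k<l}\gamma_{kl}(z_k-z_l)^2$. Here $\gamma_{kl}$ is the sum of $w/\text{length}^2$ over the bonds joining classes $k$ and $l$. The table gives
$$\gamma_{12}\gamma_{13}+\gamma_{12}\gamma_{23}+\gamma_{13}\gamma_{23}\to-\frac{32}{1+h_0^2}\ne0 ,$$
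which proves (2).

For (3), let
$$J(y,y')=|y+y'|^m-|y|^m-|y'|^m-mf(y)y'-mf(y')y,$$
and define $\mathrm{Rem}$ by
$$\Big(f(\phi)-\sum_if(\phi_i)\Big)\phi=\sum_{i<j}J(\phi_i,\phi_j)+(m-1)\sum_if(\phi_i)(\phi-\phi_i)+\mathrm{Rem}.$$
The integral of the left side over a period cell in $\mathbb R^N$ is $\mathcal C$. We treat the three terms on the right.

*The middle term.* The integral $\int f(\phi_i)(\phi-\phi_i)$ is a multiple of $L(\phi-\phi_i)(x_i)$, which is zero.

*The pairs.* Invert about $x_j$ and use logarithmic polar coordinates. This gives
$$\int J(\phi_i,\phi_j)=2|\mathbb S^{N-1}|\,|w_{ij}|^{m/2}\int_0^\infty J(e^{\alpha t},\pm e^{-\alpha t})\,dt,\qquad\pm=\operatorname{sgn}w_{ij}.$$
By Taylor's formula, $(1\pm y)^m-1\mp my=y^2(1+O(\eta))$ for $0\le y\le1$. So the last integral is
$$\frac{1+O(\eta)}{N-4s}-\frac1N\mp\frac m{2s}=\mp\frac m{2s}+O(N^{-2}).$$
By (3.1), the contribution of the pairs to $\mathcal C/|\mathbb S^{N-1}|$ is
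$$-\frac ms\sum w\big(|w|^{s/\alpha}-1\big)+O(N^{-2})=-\frac m\alpha(\log4+o(1)).$$

*The remainder.* At a given point, list the numbers $\phi_i$ as $y_1,y_2,\dots$ by decreasing modulus, with partial sums $s_j$. Write $F(t)=|t|^m$ and $\Delta_yF=F(\cdot+y)-F$. The identity $\Delta_{x+y}=\Delta_x+\Delta_y+\Delta_x\Delta_y$ yields
$$\mathrm{Rem}=\sum_{j<l}\Delta_{s_{j-1}}\Delta_{y_j}\Delta_{y_l}F(0).$$
Since $F''$ is $\eta$-Hölder,
$$|\mathrm{Rem}|\le6\sum_{i<j<l}|y_i|^\eta|y_jy_l|\le6\sum_{i<j<l}|y_iy_jy_l|^{m/3}.$$
Inversion and the Riesz composition formula give
$$\frac1{|\mathbb S^{N-1}|}\int|\phi_i\phi_j\phi_l|^{m/3}=\frac{\Gamma(N/2)\Gamma(N/6)^3}{2\Gamma(N/3)^3}\,|w_{ij}w_{jl}w_{il}|^{m/6}.$$
By Stirling's formula the coefficient is $O((\sqrt3/2)^N)$. The sum of the weights over triples modulo translations is bounded, because $\sum|w|^{1/3}$ is. Hence $\mathcal C<0$ for large $N$. ∎

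## 4. Three layers in equilibrium

Write $\mathbb R^N=\mathbb C^n$, with $n$ even. Label the edges of the cycle $\mathbb Z/n$ alternately A and B. To an edge $\{i,j\}$ attach the flat torus
$$(x_i,x_j)=2^{-1/2}\big(e^{\mathrm i(X+Y)},e^{\mathrm i(X-Y)}\big),\qquad\text{other coordinates }0. \tag{4.1}$$
Let $\sigma_A,\sigma_B$ be the uniform probability measures on the unions of the tori of each type. Both have mean zero and covariance $\mathrm{Id}/N$. For $E\in\{A,B\}$ set
$$G_E(t)=\iint(2\cosh t-2\theta\cdot\theta')^{-\alpha}\,d\sigma_A(\theta)\,d\sigma_E(\theta'),\qquad\Lambda(T)=\frac{G_A'(2T)}{G_B'(T)}.$$
Then $(T,-T)$ is a critical point of
$$\mathcal G(t_+,t_-)=G_A(t_+-t_-)-\Lambda(T)\big(G_B(t_+)+G_B(t_-)\big).$$

**Lemma 3.** *For large $N$ we have $\Lambda'<0$, and there is $T_*>1/5$ with $\Lambda(T_*)=2\cosh\alpha T_*$. For $T$ near $T_*$, the critical point $(T,-T)$ is nondegenerate.*

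*Proof.* Regard $\Xi=2\cosh t-2\theta\cdot\theta'$ as a random variable; its mean is $2\cosh t$. We have $-G_E'=2\alpha\sinh t\,H_E$, where $H_E=\mathbb E\,\Xi^{-\alpha-1}$. Chebyshev's inequality $\mathbb E\,\Xi^{-\alpha-1}\le\mathbb E\,\Xi\cdot\mathbb E\,\Xi^{-\alpha-2}$ gives
$$-(\log H_E)'\ge(\alpha+1)\tanh t. \tag{4.2}$$
Tori of different types share at most one coordinate, so $\theta\cdot\theta'\le1/2$ when $E=B$. Hence $H_B\le1$ and
$$-(\log H_B)'\le(\alpha+1)\frac{2\sinh t}{2\cosh t-1}\le\tfrac32(\alpha+1)\tanh2t.$$
Since $\Lambda=2\cosh T\,H_A(2T)/H_B(T)$, we obtain
$$(\log\Lambda)'\le\tanh T-\tfrac12(\alpha+1)\tanh2T<0.$$

For $E=A$ and $t=2/5$, the event $\Xi\le1/2$ has probability at least $c/N$. Thus $\Lambda(1/5)\ge c2^\alpha/N>2\cosh(\alpha/5)$, and $T_*$ exists.

The Hessian of $\mathcal G$ has eigenvalues $\Lambda'(T)G_B'(T)$ and $-\Lambda G_B''(T)$. The first is nonzero. So is the second, because (4.2) gives $(\log|G_B'|)'\le\coth T-(\alpha+1)\tanh T<0$ for $T\ge1/5$. ∎

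From now on $N$ and $s$ are fixed, and constants may depend on them. For small $\delta>0$, choose $T<T_*$ so that
$$\Lambda:=\Lambda(T)=2\cosh\alpha T+\delta.$$
We use three layers $\nu\in\{+,0,-\}$, of types A, B, A, with $\Lambda_\pm=1$, $\Lambda_0=-\Lambda$ and $t_0=0$. Take parameters satisfying
$$|\lambda_\nu-1|\le\delta^3,\qquad|(t_+,t_-)-(T,-T)|\le\delta^2. \tag{4.3}$$
Let $\pi_\nu$ be $\lambda_\nu\Lambda_\nu e^{\alpha t_\nu}$ times the image under $x\mapsto e^{t_\nu}x$ of $\sigma_A$ or $\sigma_B$, according to the type. Put $\Phi=I(\pi_++\pi_0+\pi_-)$.

The derivatives of $\Phi$ are bounded near $0$, and Taylor expansion gives
$$\Phi(x)=-\delta+O(\delta^2)+(b+O(\delta))|x|^2+O(|x|^3), \tag{4.4}$$
where
$$b=\frac{2a(1-s)}N\big(\cosh((\alpha+2)T_*)-\cosh(\alpha T_*)\big)>0.$$
Note that $b$ would vanish for $s=1$. Fix $r_0<e^{-T_*}/5$ such that $\Phi\ge-\frac32\delta+\frac b2|x|^2$ on $B_{2r_0}$ for all small $\delta$. Fix a radial $\zeta\in C_c^\infty(B_{2r_0};[0,1])$ equal to $1$ on $B_{r_0}$.

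## 5. Gluing

In Sections 5 and 6, $\delta$ is small and fixed, and $\varepsilon\to0$. The constants $C,c$ are independent of both. All estimates are uniform in the parameters.

### The symmetry group

By the prime number theorem, there are distinct odd primes $p_1,\dots,p_4$ such that $h_A=p_2/p_1$ and $h_B=p_4/p_3$ satisfy
$$h_A,\,h_B=h_*-\frac{\mathcal C}{S'}\varepsilon^{2s}+O(\varepsilon^2),\qquad(p_3/p_1)^{\alpha-2}=\Lambda+O(\varepsilon). \tag{5.1}$$
Let $k_0$ be a proper multiple of $p_1p_2p_3p_4$. Put $\ell_A=\pi p_1/k_0$, $\ell_B=\pi p_3/k_0$ and $R=1/\ell_A$. Take $k_0$ so large that $R\ge\varepsilon^{-2}$.

Let $\mathcal S_0$ be the group of rotations $x_i\mapsto e^{\mathrm i\pi n_i/k_0}x_i$, where the integers $n_i$ satisfy

* $n_i+n_j\in2p_1\mathbb Z$ and $n_i-n_j\in2p_2\mathbb Z$ on A-edges;
* $n_i+n_j\in2p_3\mathbb Z$ and $n_i-n_j\in2p_4\mathbb Z$ on B-edges.

A solution of these conditions on one edge extends to the whole cycle, by the Chinese remainder theorem. Indeed, modulo $2$ we extend it by a constant, and modulo each $p_i$ the conditions involve pairwise disjoint edges. Therefore, on each torus (4.1) of type $E$, the group $\mathcal S_0$ induces exactly the translations by $\ell_E(\mathbb Z\times h_E\mathbb Z)$.

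Call the points $(X,Y)\in\ell_E(b_k+\mathbb Z\times h_E\mathbb Z)$ of these tori the *sites* of type $E$ and class $k$. Let $\mathcal S$ be generated by $\mathcal S_0$, complex conjugation, and the label-preserving symmetries of the cycle. The sites of a given type and class form one $\mathcal S$-orbit.

The stabilizer of a site $\theta$ on the torus of $\{i,j\}$ contains a nontrivial rotation of each other coordinate. It also contains elements inducing $(X,Y)\mapsto(-X,-Y)$ and $(X,Y)\mapsto(X,-Y)$, in coordinates centered at $\theta$. Hence **its fixed subspace is $\mathbb R\theta$**.

### The approximate solution

In addition to (4.3), take $y_\nu,z_\nu\in\mathbb R^2$ with
$$|y_\nu|,\ |z_\nu|\le\varepsilon^{3s/2}. \tag{5.2}$$
There are 17 parameters in all. Put $q_\nu=\lambda_\nu(q^*+(y_\nu,0))$ and $z_{\nu3}=0$. Write $\ell_\nu,h_\nu$ for the values belonging to the type of layer $\nu$.

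For each site $\theta$ of that type and of class $k$, take a bubble with
$$\xi=Re^{t_\nu+\ell_\nu z_{\nu k}}\theta,\qquad\mu=Re^{t_\nu}\ell_\nu\,\varepsilon|q_{\nu k}|^{1/\alpha},\qquad\text{and sign }\operatorname{sgn}(\Lambda_\nu q_{\nu k}).$$
Enumerate the signed bubbles as $U_j$. Put $W=\sum_jU_j$ and $e_j=\xi_j/|\xi_j|$.

We have $\mu_j\asymp\varepsilon$. The centers are uniformly separated, and $B_r(\xi_j)$ contains $\asymp\min(1+r,R)^2$ of them. Let $r_j=|x-\xi_j|$ and $d=\min_jr_j$. For $\beta\ge0$ and $\beta'>2$, dyadic summation gives
$$\Sigma_{\beta,\beta'}:=\sum_j(\varepsilon+r_j)^{-\beta}(1+r_j)^{\beta-\beta'}\asymp(\varepsilon+d)^{-\beta}(1+d)^{\beta-\beta'}\min(1+d,R)^2. \tag{5.3}$$
Estimating the potential of each summand gives
$$I\Sigma_{\beta,N+s}\le C\,\Sigma_{\beta-2s,a}\qquad(2s<\beta<N). \tag{5.4}$$

Set
$$\omega=\Sigma_{2s,a},\qquad\omega_0=\Sigma_{0,a},\qquad P=\varepsilon^{2s}(\varepsilon+d)^{-4s}(1+d)^s.$$
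Since $a\ge8$, (5.3) implies
$$\begin{gathered}
\Big(\sum_j|U_j|\Big)^\eta\le CP,\qquad\omega_0^\eta\le C(1+d)^{-3s},\qquad\varepsilon^{2s}\omega+R^{2-a}U(x/R)\le C\omega_0,\\
P\omega_0\asymp\varepsilon^{2s}\Sigma_{4s,N+s},\qquad P\omega\asymp\varepsilon^{2s}\Sigma_{6s,N+s}.
\end{gathered}\tag{5.5}$$

### The linear problem

Let $\mathcal X$ be the space of continuous $\mathcal S$-invariant functions with finite norm $\|\psi\|=\sup|\psi|/\omega$. Choose $Y^0$ radial and $Y=(Y^1,\dots,Y^N)$ equal to $x$ times a radial function, all in $C_c^\infty(B_1)$, with $\int Y^iZ^l=\delta_{il}$. For coefficients $\mathfrak m=(\mathfrak m^0_j,\mathfrak m^1_j)$ constant on each of the nine orbits of bubbles, put
$$H=\sum_j\mu_j^{-4s}\big(\mathfrak m_j^0Y^0+\mathfrak m_j^1\,e_j\cdot Y\big)\Big(\frac{x-\xi_j}{\mu_j}\Big).$$
We impose the conditions
$$\int\psi\,Y^i\Big(\frac{x-\xi_j}{\mu_j}\Big)dx=0\qquad\text{for all }j\text{ and }0\le i\le N. \tag{5.6}$$
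By the description of the stabilizers, these are 18 conditions on $\mathcal X$.

**Lemma 4.** *For small $\varepsilon$ and $g\in\mathcal X$, the equation $\psi-I(f'(W)\psi)+IH=g$ has a unique solution $(\psi,\mathfrak m)\in\mathcal X\times\mathbb R^{18}$ satisfying (5.6). Moreover $\|\psi\|+|\mathfrak m|\le C\|g\|$.*

*Proof.* Suppose that $\|\psi\|+|\mathfrak m|=1$ and $\|g\|\to0$ along a sequence $\varepsilon\to0$. Since $|f'(W)\psi|+|H|\le CP\omega$, estimates (5.3)–(5.5) give
$$\frac{|\psi|}\omega\le C\Big(\frac{\varepsilon(1+d)}{\varepsilon+d}\Big)^{2s}+o(1). \tag{5.7}$$

Pick one center in each orbit, and let $\tilde\psi(x)=\mu_j^{2s}\psi(\xi_j+\mu_jx)$. Up to $o(1)$ these functions are locally equicontinuous, so a subsequence converges locally uniformly. In the rescaled equation, the source on $|x|\le c/\varepsilon$ is dominated by $C(1+|x|)^{-6s}$. The rest of the source contributes $O(\varepsilon^{4s})$ on compact sets. So the limit is bounded and satisfies
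$$\tilde\psi=I\big(f'(U)\tilde\psi-\mathfrak m^0Y^0-\mathfrak m^1e\cdot Y\big).$$
Testing with $f'(U)Z^i$ gives $\mathfrak m^0=\mathfrak m^1=0$. Then (F1) and (5.6) give $\tilde\psi=0$. Together with (5.7), this contradicts the normalization, and the estimate follows.

For fixed $\varepsilon$, the map $\psi\mapsto I(f'(W)\psi)$ is compact on $\mathcal X$. Indeed, on bounded sets its sources are $O((1+|x|)^{-N-s})$, so $|x|^aI(f'(W)\psi)$ converges uniformly at infinity. The Fredholm alternative gives existence. ∎

### The nonlinear problem

For $\psi\in\mathcal X$ put
$$v=W+\psi,\qquad w=\mathcal R\big(-\zeta(\cdot/R)\,v\big)=I\varrho,\qquad u=v+w.$$

**Lemma 5.** *For small $\varepsilon$ there is $(\psi,\mathfrak m)$, depending continuously on the parameters, such that $v=I(f(u)-H)$. The function $u$ is $C^1$, and*
$$\begin{gathered}
|\psi|\le C\varepsilon^{\alpha+2s}\omega,\qquad0\le w\le C\varepsilon^\alpha R^{2-a}U(x/R),\\
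\Big|f(u)-\sum_jf(U_j)\Big|+|H|\le C\varepsilon^{\alpha+2s}\Sigma_{4s,N+s}.
\end{gathered}\tag{5.8}$$

*Proof.* We must solve the equation of Lemma 4 with $g=I\mathcal N(\psi)$, where
$$\mathcal N(\psi)=f(u)-\sum_jf(U_j)-f'(W)\psi.$$
We work in the ball $\|\psi\|\le C_1\varepsilon^{\alpha+2s}$.

On $B_{2r_0R}$ we have $\omega\asymp R^{2-a}$ and $|v|\le C\varepsilon^\alpha R^{2-a}$. So (2.1) gives the bound on $w$. It also gives $|w-w'|\le C\|\psi-\psi'\|\omega_0$ for two choices $\psi,\psi'$.

If $\xi_j$ is the center nearest to $x$, then $\sum_{i\ne j}|U_i(x)|\le C\varepsilon^\alpha\omega_0(x)$. Hence $|\mathcal N(0)|\le C\varepsilon^\alpha P\omega_0$, and $\|I\mathcal N(0)\|\le C\varepsilon^{\alpha+2s}$.

Since $f'$ is $\eta$-Hölder,
$$|\mathcal N(\psi)-\mathcal N(\psi')|\le C(\varepsilon^\alpha\omega_0)^\eta|\psi-\psi'|+CP|w-w'|\le C\varepsilon^{2s}\|\psi-\psi'\|\,\Sigma_{4s,N+s}.$$
So $I\mathcal N$ has Lipschitz constant $O(\varepsilon^{2s})$. For $C_1$ large and $\varepsilon$ small, the contraction principle gives the solution, its continuous dependence, and (5.8).

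Finally, $I$ gains $2s$ derivatives, and $\mathcal R$ preserves moduli of continuity. Iterating gives $v\in C^{1,\beta}$ for some $\beta>0$. Then $w\in C^1$ by (F2). ∎

## 6. Removing the multipliers

We now choose the parameters so that $H=0$.

### Forces within a layer

Fix a bubble $U_j$ of class $k$ in layer $\nu$, and drop the index $\nu$. Rescale conformally by the factor $Re^{t_\nu}\ell_\nu\asymp1$, and change the overall sign if $\nu=0$. The local lattice is then that of Section 3, and $\int f(U_j)=\varepsilon^\alpha q_k$. Put
$$Z_k=\alpha^{-1}\mu_j\partial_{\mu_j}U_j,\qquad Z_k'=e_j\cdot\partial_{\xi_j}U_j.$$

**Lemma 6.** *With $M=M(z,h)$,*
$$\varepsilon^{-a}\int HZ_k=q_k(Mq)_k+\varepsilon^{2s}\big(\lambda^mD_k+o(1)\big),$$
$$\varepsilon^{-a}\int HZ_k'=\partial_{z_k}\big(\tfrac12q\cdot Mq\big)+O(\varepsilon^{2s}).$$

*Proof.* For $Z=Z_k$ or $Z_k'$ we have $Z=I(f'(U_j)Z)$. Testing the equation with $f'(U_j)Z$ gives
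$$\int HZ=\int\Big[f(u)-\sum_if(U_i)-f'(U_j)\psi\Big]Z. \tag{6.1}$$

Let $W_j=W-U_j$. The centers at distance $r\le cR$ from $\xi_j$ differ from their flat positions by $O((1+r)^2/R)$. There are $O(R^2)$ other centers. Since $R\ge\varepsilon^{-2}$,
$$\begin{aligned}
\varepsilon^{-\alpha}W_j(\xi_j)&=(Mq)_k+O(\varepsilon^2),\\
\varepsilon^{-\alpha}q_k\,\partial_{e_j}W_j(\xi_j)&=\partial_{z_k}(\tfrac12q\cdot Mq)+O(\varepsilon^2).
\end{aligned}\tag{6.2}$$
Pass to a subsequence along which $\lambda$ converges. In local coordinates, (5.8) shows that $\varepsilon^{-\alpha}u\to\lambda\phi$ almost everywhere. Also $\varepsilon^{-\alpha}Z_k\to\lambda\phi_k$.

First take $Z=Z_k$, so that $|Z|\le|U_j|$. Let $B$ be a small ball of fixed radius about $\xi_j$.

Outside $B$, the integrand of (6.1) is bounded by $C\varepsilon^N(1+r_j)^{-a}\Sigma_{4s,N+s}$. Each summand of $\Sigma_{4s,N+s}$ is dominated by a translate of one integrable function. By (5.4) applied to one summand, the $i$-th contributes at most $C\varepsilon^N(1+|\xi_i-\xi_j|)^{-a}$ to the integral. So dominated convergence applies after division by $\varepsilon^N$.

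Inside $B$, the bracket in (6.1) equals
$$f'(U_j)W_j+f'(U_j)w-\sum_{i\ne j}f(U_i)+O\big(\varepsilon^{a}|U_j|^{\eta-1}\big).$$
The term with $w$ contributes $O(\varepsilon^aR^{2-a})=o(\varepsilon^N)$. Let $T_1$ be the first-order Taylor polynomial of $W_j$ at $\xi_j$. It is $o(\varepsilon^\alpha)$, because $\phi-\phi_k=O(|x-b_k|^2)$. By radial symmetry,
$$\int_Bf'(U_j)T_1Z=\varepsilon^\alpha q_kW_j(\xi_j)+o(\varepsilon^N).$$
What remains of the integrand is bounded by the integrable function
$$C\varepsilon^N\big(r_j^{2-N-2s}+r_j^{-a}+r_j^{-4s}\big).$$
Dominated convergence now gives
$$\int HZ_k=\varepsilon^\alpha q_kW_j(\xi_j)+\varepsilon^N\big(\lambda^mD_k+o(1)\big).$$

Next take $Z=Z_k'$. This function is odd about $\xi_j$, and $|Z|\le C|U_j|/(\varepsilon+r_j)$. Inside $B$, expand $W_j$ to second order and $\sum_{i\ne j}f(U_i)$ to order zero. The even terms integrate to zero. The linear term gives $\varepsilon^\alpha q_k\partial_{e_j}W_j(\xi_j)+O(\varepsilon^N)$. All other terms give $O(\varepsilon^N)$ by the same bounds, with $r_j^{-4s-1}$ in place of $r_j^{-4s}$. Now apply (6.2). ∎

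Recall that $M(0,h_*)q^*=0$ and that $M$ is even in $z$. Lemma 6, (5.1) and (5.2) therefore give, in each layer,
$$\begin{aligned}
\varepsilon^{-a}\textstyle\int HZ_k&=\lambda^2q_k^*(M'y)_k+O(\varepsilon^{2s}),&&k=1,2,\\
\varepsilon^{-a}\textstyle\int HZ_k'&=\lambda^2(M''z)_k+O(\varepsilon^{2s}),&&k=1,2,\\
\varepsilon^{-N}\textstyle\sum_{k=1}^3\int HZ_k&=\mathcal C(\lambda^m-\lambda^2)+o(1).
\end{aligned}\tag{6.3}$$

### Forces between layers

These forces are far smaller than the errors in (6.3), so we extract them from an exact identity.

Let $Q\asymp\varepsilon^\alpha R^2$ be $\varepsilon^\alpha\sum_kq_k^*$ times the number of A-sites of one class. Put $\hat u(x)=R^aQ^{-1}u(Rx)$, and define $\hat v$ and $\hat w=I\hat\varrho$ in the same way. Then $\hat v=I\hat g$, where
$$\hat g=R^NQ^{-1}(f(u)-H)(R\,\cdot).$$

The number of sites of type $E$ is proportional to $\ell_E^{-2}h_E^{-1}$, and $\int\Sigma_{4s,N+s}\le CR^2$. So (5.1) and (5.8) imply:

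**(L)** *$\hat g$ is bounded in $L^1$, and $\hat g-\sum_\nu\pi_\nu\to0$ weakly. Outside any fixed neighborhood of the layers, $|\hat g|\le o(1)(1+|x|)^{-N-s}$.*

In particular $\hat v=\Phi+o(1)$ on $B_{3r_0}$, and so
$$\hat v\ge-2\delta+\tfrac b2|x|^2\quad\text{on }B_{2r_0}. \tag{6.4}$$
Hence $\hat\varrho$ is supported in $B_{C\sqrt\delta}$. By (2.1), its mass is $O(\delta^{1+\alpha})$. Near its support $\hat u\ge0$, and on its support $\hat u=0$. Thus $u$ and $\nabla u$ both vanish on $\operatorname{supp}\varrho$.

Let $\mathcal D=x\cdot\nabla+\alpha$. The kernel
$$\mathcal D_x|x-y|^{-a}=-\alpha(|x|^2-|y|^2)|x-y|^{-a-2}$$
is antisymmetric. Also $f(u)\mathcal Du=\operatorname{div}(x|u|^m/m)$, and $\mathcal Du=0$ on $\operatorname{supp}\varrho$.

Write $u=Ig$ with $g=f(u)-H+\varrho$. Let $\chi\in C_c^\infty$ be constant near $\operatorname{supp}\varrho$. Symmetrizing $\int\chi\,\mathcal Du\,dg$ gives
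$$\int\chi H\,\mathcal Du=-\frac1m\int|u|^m\,x\cdot\nabla\chi-\iint K_\chi\,dg\,dg, \tag{6.5}$$
where
$$K_\chi(x,y)=\tfrac12(\chi(x)-\chi(y))\,\mathcal D_x|x-y|^{-a}.$$
To justify this, mollify $g$ and use $u\in C^1$. The bound $|K_\chi|\le C|x-y|^{-a}$ is uniform under dilations of $\chi$. Letting $\chi\to1$ by dilation, we obtain
$$\int H\,\mathcal Du=0. \tag{6.6}$$

Let $F_\nu$ be the part of this integral coming from layer $\nu$. Apply (6.5) with a radial cutoff at scale $R$ that selects this layer. The kernel $K_\chi$ vanishes when both points are near the same layer, or both are near the origin. So (L) lets us pass to the limit:
$$\begin{aligned}
-R^aQ^{-2}F_\pm&=\int\mathcal DI\Big(\hat\varrho+\sum_{\nu\ne\pm}\pi_\nu\Big)\,d\pi_\pm+o(1)\\
&=\partial_{t_\pm}\mathcal G(t_+,t_-)+O(\delta^3)+o(1).
\end{aligned}\tag{6.7}$$
Here the sum runs over the two other layers.

**Proposition 7.** *For small $\delta$ and all sufficiently small $\varepsilon$, some choice of the parameters gives $H=0$.*

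*Proof.* The 15 quantities in (6.3) and the two in (6.7) define a continuous map on the product of balls (4.3), (5.2). On each boundary face, the corresponding leading term dominates its error:

* for $y_\nu$ and $z_\nu$, because $\varepsilon^{3s/2}\gg\varepsilon^{2s}$ and $M',M''$ are invertible;
* for $\lambda_\nu$, because $\mathcal C\neq0$ and $\delta$ is fixed;
* for $(t_+,t_-)$, because $|\nabla\mathcal G|\ge c\delta^2$ on that face, by Lemma 3.

The map formed by the leading terms has exactly one zero, which is nondegenerate. By Brouwer degree, all 17 quantities vanish at some point. There (6.6) also gives $F_0=0$.

By the choice of the $Y^i$, the equations $\int HZ_k=0$ imply $\mathfrak m_j^0=o(|\mathfrak m|)$ for all $j$. Likewise $\int HZ_k'=0$ implies $\mathfrak m_j^1=o(|\mathfrak m|)$ in classes 1 and 2.

On $B_{\mu_j}(\xi_j)$ we have $u=U_j(1+o(1))$. Integrating by parts,
$$F_\nu=-\sum_{j\text{ in layer }\nu}(\operatorname{sgn}U_j)\,|\xi_j|\,\mu_j^{N-4s-\alpha-1}\big(\mathfrak m_j^1+o(|\mathfrak m|)\big).$$
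The three classes have comparable coefficients in this sum. So $F_\nu=0$ gives $\mathfrak m_j^1=o(|\mathfrak m|)$ in class 3 as well. Thus $|\mathfrak m|=o(|\mathfrak m|)$, and $\mathfrak m=0$. ∎

We have obtained a sign-changing solution of
$$\hat u=I(\hat\kappa f(\hat u)+\hat\varrho),\qquad\hat\kappa=R^{2s}(QR^{-a})^\eta\to0.$$
It remains to identify its contact set.

## 7. The contact set is nearly a ball

Split $\hat v=\Psi+v'$, where $v'=\hat\kappa I(1_{B_{3r_0}}f(\hat u))$. For fixed $\delta$, (L) gives $\Psi-\Phi\to0$ in $C^\infty_{\rm loc}(B_{3r_0})$, and $v'\to0$ uniformly. Repeating the regularity iteration of Lemma 5 on shrinking balls gives $v'\to0$ in $C^1(\overline B_{2r_0})$.

Now let $\delta\to0$ along a sequence, with $\varepsilon\to0$ sufficiently fast. From here on, $o(1)$ refers to this sequence. Set
$$\tilde u(x)=\delta^{-1}\hat u\big(\sqrt{a\delta/(Nb)}\;x\big),$$
and define $\tilde v,\tilde w$ likewise. By (4.4), $\tilde v\to v_0=\frac aN|x|^2-1$ in $C^1_{\rm loc}$.

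Fix $\zeta_0\in C_c^\infty(B_5;[0,1])$ equal to $1$ on $B_4$. By (6.4), $\tilde w=\mathcal R(-\zeta_0\tilde v)$. Put
$$\bar u=\zeta_0\tilde v+\tilde w\ge0,\qquad K=\{\bar u=0\}\subset B_3.$$
The functions $\bar u$ are $C^1$ and uniformly Lipschitz. They agree with $\tilde u$ in $B_4$. By (2.1) and (F3), they converge uniformly to $\bar u_0=\zeta_0v_0+I\varrho_0$. The splitting of $\hat v$ shows that
$$L\bar u=\kappa f(\bar u)+e\quad\text{in }B_3\setminus K, \tag{7.1}$$
where $\kappa\to0$ and $e\to e_0=L(\zeta_0v_0)$ in $C^\infty(\overline B_3)$.

The limit $\bar u_0$ is $C^1$ and vanishes on $\overline B_1$. Since $\Delta|x|^{-a}=a(2-2s)|x|^{-a-2}$, we have $\Delta\bar u_0\ge c(|x|-1)^{s-1}$ for $1<|x|<4$. Integrating radially,
$$\partial_r\bar u_0\ge c(|x|-1)^s\qquad(1<|x|<4). \tag{7.2}$$

### Step 1: $B_{1-o(1)}\subset K\subset B_{1+o(1)}$

The second inclusion follows from (7.2). For the first, fix $\tau>0$ and let $y=\bar u1_{B_{1-\tau}}$. Then $\|y\|_\infty\to0$. On $B_{1-2\tau}\setminus K$,
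$$Ly=e_0-L\bar u_0+o(1)=-\varrho_0+o(1)\le-c_\tau.$$

Suppose $\bar u(x_1)>0$ for some $x_1\in B_{1-3\tau}$. Take a smooth $\chi\ge0$ with $\chi(x_1)=0$ and $\chi=1$ outside $B_\tau(x_1)$. Then $y-\|y\|_\infty\chi$ has a positive global maximum in $B_\tau(x_1)\setminus K$. At that point $Ly\ge-o(1)$, a contradiction.

### Step 2: $\partial K$ is uniformly Lipschitz

Let $D=B_2\setminus K$. By (7.1), each derivative $\partial_\xi\bar u$ has bounded $L\partial_\xi\bar u$ in $D$. It also vanishes on $K$.

In a smooth annulus, solutions with bounded data grow at most like $\operatorname{dist}^s$ from a hole on which they vanish [RS2]. By Step 1 and comparison,
$$|\nabla\bar u|\le C(|x|-1+o(1))_+^s\quad\text{in }B_{3/2}. \tag{7.3}$$
With interior estimates, this gives $\nabla\bar u\to\nabla\bar u_0$ uniformly in $B_{3/2}$.

Let $|x_0|=|\xi|=1$ with $\xi\cdot x_0\ge1/2$. By (7.2), the uniformly bounded function $y=\partial_\xi\bar u$ satisfies
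$$y=0\text{ on }K,\qquad|Ly|\le C\text{ in }D,\qquad y\ge c(|x|-1)_+^s-o(1)\text{ in }B_{1/8}(x_0). \tag{7.4}$$

We claim that (7.4) forces $y\ge0$ in $B_r(x_0)$, for a small fixed $r$. Let $\tau=\sup_{B_{1/8}(x_0)}y^-=o(1)$. Take a smooth $\chi\ge0$ that vanishes on $B_r(x_0)$ and equals $1$ outside $B_{2r}(x_0)$. If the claim fails, the minimum of $y+\tau\chi$ over $B_{1/8}(x_0)$ is negative. It is attained at some $x_2\in D\cap B_{2r}(x_0)$.

Consider the integral defining $L(y+\tau\chi)(x_2)$. The ball $B_r((1+4r)x_0)$ contributes at most $-cr^{-s}$. The rest of $B_{1/8}(x_0)$ contributes at most $0$, and its exterior at most $C$. For small $r$ this contradicts $|Ly|\le C$, which proves the claim.

So $\bar u$ is locally monotone in a fixed cone of directions, and $\partial K$ is uniformly Lipschitz.

Let $V$ solve $LV=0$ in $D$, with $V=0$ on $K$ and $V=1$ outside $B_2$. It obeys the bound in (7.3). Hence $y=\partial_\xi\bar u-c_0V$ also satisfies (7.4), for a small $c_0>0$. It follows that
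$$|\nabla\bar u|\ge c_0V\quad\text{near }\partial K. \tag{7.5}$$

### Step 3: boundary expansions

Fix $x_0\in\partial K$, and put $V_r=V(x_0+rx_0/|x_0|)$. We use two known results. Their constants depend on the domain only through the stated regularity bounds. In both, $y\ge0$ is bounded, is $L$-harmonic in $D\cap B_r(x_0)$, and vanishes continuously on $K$.

**(B1)** [B] *Lipschitz boundary.* There are $\beta_0,\beta_1\in(0,1)$ with the following properties. For $r'<r$,
$$V_{r'}\ge c(r'/r)^{2s-\beta_1}V_r.$$
The scale-invariant $C^{\beta_0}$ norm of $y/V$ on $D\cap B_{r/2}(x_0)$ is at most $C\|y\|_\infty/V_r$.

**(B2)** [RS3; AR, Theorem 1.3] *Boundary of class $C^{\beta_0}$, with $1<\beta_0<2$ and $\beta_0\pm s\notin\mathbb N$.* Then $V\asymp\operatorname{dist}(\cdot,K)^s$ near $K$, and the estimate for $y/V$ holds with this $\beta_0$. The quotient is also $C^{\beta_0}$, with corresponding bounds, if $y$ changes sign and $Ly$ is smooth.

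To get the scaled form of (B2) from [AR], truncate $V$ outside $B_{2r}(x_0)$. After rescaling, this only adds a uniformly smooth right-hand side.

Let $G_D$ be the Green operator of $D$.

**Lemma 8.** *In either setting, let $0<\beta<\beta_0$ with $\beta\ne1$. Suppose $|F(x)|\le V_r\,r^{\beta-2s}$, where $r=|x-x_0|$. Then there is a polynomial $p$ of degree less than $\beta$, with bounded coefficients, such that*
$$|G_DF/V-p|\le C|x-x_0|^\beta\quad\text{in }D.$$

*Proof.* We first show that
$$G_D1_{B_r(x_0)}\le Cr^{2s}V/V_r. \tag{7.6}$$
By the maximum principle, it suffices to consider $x\in D\cap B_{2r}(x_0)$. Let $\bar x\in\partial K$ be nearest to $x$. Cover $B_r(x_0)$ by $B_{4|x-\bar x|}(\bar x)$ and dyadic annuli about $\bar x$.

The Green potential of a piece of radius $r'$ is at most $Cr'^{2s}$ everywhere. By (B1), or by Harnack's inequality for the innermost piece, its value at $x$ is at most $Cr'^{2s}V(x)/V_{r'}$, with $V_{r'}$ based at $\bar x$. The growth bound in (B1) makes the sum geometric. This gives (7.6).

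Now let $y_r=G_D(F1_{B_{2r}(x_0)\setminus B_r(x_0)})$ for dyadic $r$. Then $\|y_r\|_\infty\le Cr^\beta V_r$, and (7.6) gives $|y_r/V|\le Cr^\beta$. Let $p_r$ be the Taylor polynomial of $y_r/V$ at $x_0$ of degree $\lfloor\beta\rfloor$. Put $t=|x-x_0|$ and $\beta_2=\min(\beta_0,\lceil\beta\rceil)$.

Applying (B1) or (B2) to the potentials of the positive and negative parts of $F$, we get
$$|y_r/V-p_r|\le Cr^\beta\min\big\{(t/r)^{\lfloor\beta\rfloor},(t/r)^{\beta_2}\big\}.$$
The coefficients of $p_r$ of order $i$ are $O(r^{\beta-i})$. Since $\lfloor\beta\rfloor<\beta<\beta_2$, summation over $r$ proves the lemma. ∎

### Step 4: uniform $C^{2,\gamma}$ bounds

In $D$ we have
$$L\partial_\xi\bar u=\kappa f'(\bar u)\partial_\xi\bar u+\partial_\xi e .$$
The right side is bounded, so it satisfies the hypothesis of Lemma 8, up to a constant, for small $\beta$. The $L$-harmonic part of $\partial_\xi\bar u$ is covered by (B1). Thus for each $x_0\in\partial K$ there is a vector $\mathbf n(x_0)$ with
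$$|\nabla\bar u(x)/V(x)-\mathbf n(x_0)|\le C|x-x_0|^\beta. \tag{7.7}$$
Hence $\mathbf n$ is uniformly $C^\beta$, and $|\mathbf n|\ge c_0$ by (7.5).

The level sets $\{\bar u=t\}$ are locally graphs converging to $\partial K$ as $t\downarrow0$. By (7.7), their normals converge uniformly to $\mathbf n/|\mathbf n|$. So $\partial K$ is uniformly $C^{1,\beta}$, with this normal. Now (B2) applies for some $\beta_0>1$.

Fix $x_0\in\partial K$ and a unit vector $\xi\perp\mathbf n(x_0)$. Write
$$\partial_\xi\bar u=y+G_D\big(\kappa f'(\bar u)\partial_\xi\bar u\big),\qquad Ly=\partial_\xi e\ \text{ in }D.$$
By (B2), $y/V$ is uniformly $C^{\beta_0}$ near $\partial K$.

Suppose $|\partial_\xi\bar u/V|\le C|x-x_0|^{\beta'}$; by (7.7) this holds for $\beta'=\beta$. Lemma 8 then expands $\partial_\xi\bar u/V$ at $x_0$ to any noninteger order below $\min(\beta'+2s,\beta_0)$, with zero constant term. After finitely many repetitions the order exceeds $1$. Restricting to $\partial K$, we obtain
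$$\xi\cdot\mathbf n(x)=l_\xi(x-x_0)+O(|x-x_0|^{1+\gamma}),$$
with $l_\xi$ linear and $0<\gamma\le\beta$.

Divide by $|\mathbf n(x)|=|\mathbf n(x_0)|+O(|x-x_0|^\beta)$. The tangential components of the unit normal then have an expansion of the same form. Its remaining component is $1+O(|x-x_0|^2)$. These estimates are uniform in $x_0$ and along the sequence. So the unit normal is uniformly $C^{1,\gamma}$, and $\partial K$ is uniformly $C^{2,\gamma}$.

By Step 1 and compactness, $\partial K\to\partial B_1$ in $C^2$.

## 8. Proof of Theorem 1

The function $\tilde u\in C^1(\mathbb R^N)$ vanishes on $K$ and is positive just outside $K$. It solves $L\tilde u=\kappa f(\tilde u)$ in $\mathbb R^N\setminus K$, with $\kappa>0$. It is $O(|x|^{-a})$ at infinity, and it takes both signs at the centers of the bubbles. Set
$$\Omega=\{0\}\cup\{x\neq0:\ x/|x|^2\notin K\},\qquad u^*(x)=|x|^{-a}\tilde u(x/|x|^2).$$
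The domains $\Omega$ are $C^{2,\gamma}$ and converge to $B_1$ in $C^2$. So they are eventually uniformly convex.

The function $u^*$ is bounded and vanishes outside $\Omega$. By Kelvin invariance of the critical equation, $Lu^*=\kappa f(u^*)$ in $\Omega\setminus\{0\}$. Since $N>2s$, a point is removable for bounded solutions. Interior regularity then gives $u^*\in C^1(\mathbb R^N)$.

A positive multiple of $u^*$ solves (1.1). It changes sign and is positive in $\Omega$ near $\partial\Omega$. It is $O(d_\Omega)$, so $u^*/d_\Omega^s=0$ on $\partial\Omega$. ∎

## References

[AR] N. Abatangelo, X. Ros-Oton, *Obstacle problems for integro-differential operators: higher regularity of free boundaries*, Adv. Math. 360 (2020).

[B] K. Bogdan, *The boundary Harnack principle for the fractional Laplacian*, Studia Math. 123 (1997).

[BIK] P. Biler, C. Imbert, G. Karch, *The nonlocal porous medium equation: Barenblatt profiles and other weak solutions*, Arch. Ration. Mech. Anal. 215 (2015).

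[CSS] L. Caffarelli, S. Salsa, L. Silvestre, *Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian*, Invent. Math. 171 (2008).

[DDS] J. Dávila, M. del Pino, Y. Sire, *Nondegeneracy of the bubble in the critical case for nonlocal equations*, Proc. Amer. Math. Soc. 141 (2013).

[DMPP] M. del Pino, M. Musso, F. Pacard, A. Pistoia, *Torus action on $S^n$ and sign-changing solutions for conformally invariant equations*, Ann. Sc. Norm. Super. Pisa 12 (2013).

[DSV] S. Dipierro, N. Soave, E. Valdinoci, *A fractional Hopf Lemma for sign-changing solutions*, arXiv:2307.01036.

[FW] M. M. Fall, T. Weth, *Nonexistence results for a class of fractional elliptic boundary value problems*, J. Funct. Anal. 263 (2012).

[IL] A. Iannizzotto, R. Livrea, *Four solutions for fractional $p$-Laplacian equations with asymmetric reactions*, arXiv preprint, October 2020.

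[ILPS] A. Iannizzotto, S. Liu, K. Perera, M. Squassina, *Existence results for fractional $p$-Laplacian problems via Morse theory*, Adv. Calc. Var. 9 (2016).

[MSS] S. Mosconi, N. Shioji, M. Squassina, *Nonlocal problems at critical growth in contractible domains*, arXiv:1504.00551.

[O] A. Ortega, *Boundary concentration and Pohozaev identity for the fractional $p$-Laplacian*, arXiv:2611.27394.

[RS1] X. Ros-Oton, J. Serra, *The Pohozaev identity for the fractional Laplacian*, Arch. Ration. Mech. Anal. 213 (2014).

[RS2] X. Ros-Oton, J. Serra, *The Dirichlet problem for the fractional Laplacian: regularity up to the boundary*, J. Math. Pures Appl. 101 (2014).

[RS3] X. Ros-Oton, J. Serra, *Boundary regularity estimates for nonlocal elliptic equations in $C^1$ and $C^{1,\alpha}$ domains*, Ann. Mat. Pura Appl. 196 (2017).

[S] L. Silvestre, *Regularity of the obstacle problem for a fractional power of the Laplace operator*, Comm. Pure Appl. Math. 60 (2007).

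[WY] J. Wei, S. Yan, *Infinitely many solutions for the prescribed scalar curvature problem on $S^N$*, J. Funct. Anal. 258 (2010).
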